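\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{On the Existence of Blasius Flow Past a Semi-Infinite Plate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct unforced solutions of the 2D stationary Navier--Stokes equations past a semi-infinite flat plate which tend to a uniform stream and converge downstream to the Blasius profile. The domain is the whole slit plane, leading edge included, and no inflow data are prescribed. The fluid must be allowed to slip at the edge. One may take either the exact no-slip condition outside an $O(\nu)$ neighborhood of the edge, or Navier's condition with any constant slip length above a fixed multiple of the viscosity $\nu$. Convergence holds in all derivatives, at the essentially optimal rate $x^{-\frac12+}$, and gives the Blasius drag law. The proof uses no approximate solution. It combines a regularity estimate for attached flows, uniform in the viscosity and the slip length, with compactness and degree theory.
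\end{abstract}

\section{Introduction}

Let $\Gamma=[0,\infty)\times\{0\}$ be a flat plate in the uniform stream $e_1=[1,0]$. With the viscosity scaled to one, a steady flow $\bu=[u,v]$ solves
\begin{equation}\label{NS}
\bu\cdot\nabla\bu+\nabla p=\Delta\bu,\qquad \nabla\cdot\bu=0\qquad\text{in }\mathbb{R}^2\setminus\Gamma .
\end{equation}
Write $z=x+iy$, $r=|z|$ and $\sigma=\sqrt{r-x}$. The level sets of $\sigma$ are parabolas around the plate. Given a slip length $b(x)\ge0$, the boundary conditions are
\begin{equation}\label{BC}
v=0,\quad u=\pm b(x)u_y\quad\text{for } x>0,\ y=0^\pm,\qquad\quad \bu\to e_1\ \text{ as }\sigma\to\infty .
\end{equation}
Where $b=0$, this is the no-slip condition. Blasius \cite{Bl} predicted that, far downstream, $u$ is described in $y>0$ by
\begin{equation}\label{blasius}
\bar u=f'\Big(\frac{y}{\sqrt x}\Big),\qquad 2f'''+ff''=0,\quad f(0)=f'(0)=0,\quad f'(\infty)=1 .
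\end{equation}
We recall \cite{We} that $f''>0$, $f'''\le0$, and that $f''$ has Gaussian decay. Numerically, $f''(0)\approx0.332$ and $d:=\int_0^\infty sf''(s)\,ds\approx1.721$.

For the Prandtl equations this prediction is well understood. Serrin \cite{Se} showed that (\ref{blasius}) attracts their solutions as $x\to\infty$. Iyer \cite{Iy} obtained the rate $x^{-\frac12+}$, with derivatives, for data near Blasius. Larger data and sharp rates are treated in \cite{WZ,JLY,GZh}.

For the Navier--Stokes equations, steady boundary layers over a wall at rest were justified on bounded $x$-intervals by Guo and Iyer \cite{GI} and by Gao and Zhang \cite{GZ}, and around shear profiles by G\'erard-Varet and Maekawa \cite{GM}. The result closest to ours is the global theorem of Iyer and Masmoudi, which we summarize for comparison only.

\begin{theorem}[\cite{IM}]
Consider the no-slip problem with small viscosity in the quadrant $\{x>0,\,y>0\}$. Suppose the inflow at $x=0$ is a smooth, compatible boundary layer expansion of high order, whose leading term is near a Blasius profile with its edge at $x=-1$. Then a solution exists for all $x>0$, and it approaches that profile at the rate $x^{-\frac14+}$.
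\end{theorem}

In these works the layer enters the domain already formed. They do not show that a uniform stream meeting a plate produces it. That problem has been studied formally and numerically, for $b=0$ in \cite{CL,Im,VD} and for constant $b>0$ in \cite{Mu}. The lack of an existence proof is pointed out in \cite{BW}, and we know of none for any bounded $b$. Our main result is the following.

\begin{theorem}\label{main}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and is constant near infinity. There is $B_0$ such that for every $B\ge B_0$ the problem (\ref{NS}), (\ref{BC}) with
\[ b(x)=B\,\chi(x/B^3) \]
has a solution. It is symmetric about the $x$-axis, has bounded velocity and vorticity, and is smooth up to both faces of $\Gamma\setminus\{0\}$. The following hold, with constants independent of $B$.
\begin{enumerate}
\item[(i)] $u>0$ off the plate, $|u-1|\le C(\jb r^{-\frac12}+e^{-\sigma})$, and $|v|\le C\jb r^{-\frac12}$.
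\item[(ii)] For all $i,j\ge0$, $\kappa\in(0,1)$ and $x\ge B^2$,
\begin{equation}\label{rate}
\sup_{y>0}|\p_x^i\p_y^j(u-\bar u)|\le C_{i,j,\kappa}\Big(\frac B{\sqrt x}\Big)^{1-\kappa}x^{-i-\frac j2}.
\end{equation}
\item[(iii)] The outer flow is the potential flow past a parabola: with $\psi=\int_0^yu$,
\[ R^{-\frac12}(\psi-y)(Rz)\to-d\operatorname{Re}\sqrt z\quad\text{in }C^1_{loc}(\{y>0\})\text{ as }R\to\infty. \]
\end{enumerate}
\end{theorem}

\begin{remark}
By (iii), $|u-\bar u|$ is comparable to $x^{-\frac12}$ on the ray $y=x$. Thus (\ref{rate}) with $i=j=0$ is optimal up to $\kappa$.
\end{remark}

Restoring the viscosity gives an inviscid limit.

\begin{corollary}
Let the viscosity be $\nu>0$. There is an absolute constant $K$ such that a steady flow $\bu^\nu$ past $\Gamma$, tending to $e_1$, exists under each of the following wall laws:
\begin{enumerate}
\item[(a)] no slip for $x\ge2K^3\nu$, and a slip length at most $\ell:=K\nu$ before that point;
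\item[(b)] any constant slip length $\ell\ge K\nu$.
\end{enumerate}
Whenever $\gamma:=\ell/\sqrt{\nu x}\le1$, it satisfies
\[
\sup_{y>0}\Big|u^\nu-f'\Big(\frac y{\sqrt{\nu x}}\Big)\Big|\le C_\kappa\gamma^{1-\kappa},\qquad
2\nu\int_0^xu^\nu_y(x',0^+)\,dx'=\big(4f''(0)+O(\gamma^{1-\kappa})\big)\sqrt{\nu x}.
\]
The second formula is the Blasius drag law, $4f''(0)\approx1.328$.
\end{corollary}
\begin{proof}
Set $\bu^\nu(z)=\bu(z/\nu)$ and $B=\ell/\nu$. Take $\chi$ supported in $[0,2]$ for (a), and $\chi\equiv1$ for (b). For the drag, integrate (\ref{rate}) beyond $B^2$. Before $B^2$, use the bound $|u_y(x,0)|\le C\jb x^{-\frac12}$, which the construction provides through (\ref{N}).
\end{proof}

\begin{remark}
Theorem \ref{main} does not cover $b\equiv0$, that is, no slip up to the edge itself. There the flow in $r\lesssim1$ is an order one departure from $e_1$, with no small parameter, and existence remains open. We also make no claim of uniqueness.
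\end{remark}

\subsection{Notation and Main Objects}

We work in $\HH=\{y>0\}$, with $u=\psi_y$, $v=-\psi_x$ and $\zeta=\Delta\psi$. The stream function is always recovered from $\zeta$ by
\begin{equation}\label{BS}
\psi=y-G\zeta,\qquad G\zeta(z)=\frac1{4\pi}\int_\HH\log\Big(1+\frac{4yy'}{|z-z'|^2}\Big)\zeta(z')\,dz' .
\end{equation}
To gain compactness, we let the slip length grow and we absorb the vorticity, both very far downstream. For $B\ge2$ and $0<\eta\le\frac12$, put $L=\eta^{-1-2/\eta}$ and
\[
b_\eta=b+\eta(1+x)^{\frac12+\eta}(1+x/L)^3,\qquad \mu=\Lambda(L^2+x^2)^{-\frac12}.
\]
The constant $\Lambda\ge100$ is fixed in Lemma \ref{tails}. Let $X$ be the Banach space with norm
\[ \|\zeta\|_X=\|\zeta\|_{L^3(r<1)}+\|r^2e^{2\sigma}\zeta\|_{L^\infty(r\ge1)}. \]
A \emph{regularized flow} is a bounded $\zeta\in X$, smooth on $\overline\HH\setminus\{0\}$, such that
\begin{equation}\label{reg}
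\bu\cdot\nabla\zeta+\mu\zeta=\Delta\zeta,\qquad \zeta(x,0)=0\ \ (x<0),\qquad u(x,0)=b_\eta\,\zeta(x,0)\ \ (x>0).
\end{equation}
We measure it by the least $N=N(\zeta)\in[1,\infty]$ for which
\begin{equation}\label{N}
\begin{aligned}
&N^{-1}\min(1,\sigma)\le u\le N&&\text{in }\HH,\\
&|\zeta|+r^{\frac12}|\zeta_y|+r|\zeta_x|+r|\zeta_{xx}|\le Nr^{-\frac12}e^{-\sigma}&&\text{for }r\ge1.
\end{aligned}
\end{equation}

The \emph{layer variables} at scale $R\ge2$ are obtained by replacing $\psi$ with $R^{-\frac12}\psi(Rx,R^{\frac12}y)$. In these variables we keep the letters $\psi,u,v,\zeta$ and write
\[ \eps=R^{-\frac12},\qquad\nabla=(\eps\p_x,\p_y),\qquad\Delta=\eps^2\p_x^2+\p_y^2. \]
Then $u=\psi_y$, $v=-\psi_x$, $\zeta=\Delta\psi$, and
\begin{equation}\label{layer}
u\zeta_x+v\zeta_y+\mu\zeta=\Delta\zeta,\qquad u=\beta\zeta\ \text{ on }y=0,
\end{equation}
where $\beta=R^{-\frac12}b_\eta(Rx)$, and $\mu$ now stands for $R\mu(Rx)$. We use the windows
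\[ \W_s=\{|x-1|<s,\ 0\le y<s/\eps\},\qquad \tfrac18\le s\le\tfrac12 . \]
On them $y/2\le\sigma\le y$, $|\p_x^j\mu|\le C_j\Lambda$, and
\begin{equation}\label{beta}
|\p_x^j\beta|\le C_j(1+\beta).
\end{equation}
Indeed, the contribution of $b$ to $\beta$ is constant on the window unless $R$ is comparable to $B^3$, and then it is bounded with all its derivatives. The bound (\ref{beta}) also holds for $b_\eta$ in the original variables.

A numerical subscript on $\psi,u,\zeta$, or on an expression built from them, counts $x$-derivatives: $\psi_k=\p_x^k\psi$. The unmarked norm $\|\cdot\|$ is that of $L^2$. In Sections 2 and 3 we consider a regularized flow with $N\le M$. Constants in $\lesssim$ may depend on $M,\Lambda,\chi$ and the number of derivatives, but never on $B,\eta,R$.

\subsection{Main Ideas}

We show that a coarse bound on $N$ improves itself, and then deform the uniform stream into the desired flow.

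\subsubsection*{\normalfont\textit{Step 1: Attached flows are smooth in layer variables}}
The bound $N\le M$ controls every derivative of $\zeta$, uniformly in $\eps$ and $\beta$. To prove this we test the differentiated equation against $\psi_k/u$. Such quotients were introduced by Guo and Nguyen \cite{GN} and Guo and Iyer \cite{GI}. We use the stream function form of Gao and Zhang \cite{GZ}; see also \cite{IM}. Those papers divide by an approximate solution in order to prove coercivity of a linearized operator. Here we divide by the unknown itself and ask only for a gain of regularity, so no smallness or concavity is needed. A boundary corrector allows $\beta$ to degenerate.

\subsubsection*{\normalfont\textit{Step 2: Limits do not remember $M$}}
By Step 1, rescalings with $R\to\infty$ converge smoothly to Prandtl flows that start from the uniform stream. The maximum principle bounds these by absolute constants. On bounded sets the flow tends to $e_1$ as $B\to\infty$, and this is where slip at the edge is needed. Consequently $N\le M$ implies $N\le M-1$.

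\subsubsection*{\normalfont\textit{Step 3: Continuation}}
We decrease $B$ from infinity along a Leray--Schauder continuum. By Step 2, $N$ never reaches $M$. We then let $\eta\to0$.

\subsubsection*{\normalfont\textit{Step 4: Decay}}
The resulting flow solves the Prandtl equations up to an error $O(x^{-\frac32})$. A weighted $L^1$ estimate and a barrier for Serrin's unknown, the difference of squared velocities in von Mises variables \cite{Se,Iy}, give (\ref{rate}).

\section{Outer Region: Pointwise Estimates}

\begin{lemma}[Biot--Savart Estimate]\label{BSlemma}
Let $\psi$ be given by (\ref{BS}).
\begin{enumerate}
\item[(a)] If $|\zeta|\le K\jb r^{-a}e^{-\sigma}$ with $a\in\{\frac12,\frac32\}$, then $|\bu-e_1|\le CK\jb r^{\frac12-a}\jb\sigma^{-1}$.
\item[(b)] Suppose this holds with $a=\frac12$ and that, in layer variables, $|\zeta_j|\le Ke^{-y/2}$ on $\W_s$ for $j\le k$. Then for $\rho<s$,
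\[ |(\psi-y)_k|+\jb y|\nabla(\psi-y)_k|\le C_{k,\rho,s}K\quad\text{on }\W_\rho. \]
\end{enumerate}
\end{lemma}
\begin{proof}
Take $K=1$. The kernel of $G$ satisfies $\int G\,dx'=\min(y,y')$ and
\[
|\nabla_zG|=\frac{y'}{\pi|z-z'||z-\bar z'|},\qquad
\int|\nabla_zG|\,dx'\le\frac{Cy'}{y+y'}\log\Big(2+\frac{y+y'}{|y-y'|}\Big).
\]
Therefore
\begin{equation}\label{kernel}
|g|\le e^{-y/2}\quad\Longrightarrow\quad|Gg|+\jb y|\nabla Gg|\le C.
\end{equation}
Part (a) is clear for $r\le1$, so let $r\ge1$. The integral of $y'|\zeta|$ over $S\le|z'|\le2S$ is $O(S^{2-a})$. Hence the region $|z'-z|\ge cr$ contributes to $\bu-e_1$ at most
\begin{equation}\label{far}
C_c\sum_{S\text{ dyadic}}S^{2-a}\max(S,r)^{-2}\le C_c\,r^{-a}.
\end{equation}
This suffices because $\sigma\le\sqrt{2r}$. If $x<0$, then $\zeta=O(e^{-c\sqrt r})$ on the disc $|z'-z|<r/4$. If $x\ge0$, then $|\zeta|\le Cr^{-a}e^{-y'/(2\sqrt r)}$ on that disc. We apply (\ref{kernel}) dilated by $\sqrt r$, and use $\sigma\le y/\sqrt r$. This proves (a).

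For (b), let $\omega(x,\eps y)$ be a cutoff supported in $\W_s$ and equal to one on $\W_{(\rho+s)/2}$. The operator $G$ commutes with $\p_x$, so (\ref{kernel}) in the variables $(x/\eps,y)$ handles $\omega\zeta$. The potential of $(1-\omega)\zeta$ is harmonic in $\W_{(\rho+s)/2}$ and vanishes on the wall. By (\ref{far}), its derivatives of order $j$ in the original variables are $O(R^{\frac12-j})$. This is the required bound, since $\eps\le C\jb y^{-1}$ on the window.
\end{proof}

\begin{lemma}[Coefficient Bounds]\label{coeff}
We have $0\le\zeta\le M$ and $\inf u>0$. With an absolute constant $C$,
\begin{equation}\label{uv}
|\bu-e_1|\le CM\jb\sigma^{-1},\qquad|v|\le CM\jb r^{-\frac12}.
\end{equation}
In layer variables, on $\W_{1/3}$,
\begin{equation}\label{co}
\begin{gathered}
\min(1,y)\lesssim u\lesssim1,\qquad|v|\lesssim1,\qquad|\nabla u|+|\nabla v|+|\nabla^2u|\lesssim\jb y^{-1},\\
|\zeta|+|\zeta_x|+|\zeta_y|\lesssim e^{-y/2}.
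\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
The maximum principle gives $\zeta\ge0$. The single boundary point $0$ plays no role in it, because $\zeta$ is bounded. Applied in the unit half-disc, where $b_\eta\ge1$, it gives $\zeta\le M$.

If $u$ vanished at a point of $\Gamma\setminus\{0\}$, so would $u_y=\zeta=u/b_\eta$, contradicting (\ref{N}). Since $u\in C^{3/4}$ and $u(x,0)\ge\sqrt{2|x|}/M$ for small $x<0$, also $u(0,0)>0$. Finally, $\zeta\in X$ gives $u\to1$ as $r\to\infty$. So $\inf u>0$.

In layer variables, (\ref{N}) bounds $\zeta,\zeta_y,\zeta_1$ and $\eps^2\zeta_2$ by $CMe^{-y/2}$. Lemma \ref{BSlemma}(b) then gives
\[ |v|+\jb y|\nabla v|+\eps^2\jb y|\nabla\psi_2|\le CM. \]
The identities $u_x=-v_y$ and $u_y=\zeta-\eps^2\psi_2$ yield (\ref{co}). We also obtain the bound on $v$ in (\ref{uv}) in the sector
\[ \Sigma=\{x\ge2,\ 0\le y\le x/8\}. \]
Outside $\Sigma$ we have $\jb\sigma\ge c\jb r^{\frac12}$, and Lemma \ref{BSlemma}(a) gives the rest of (\ref{uv}).
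\end{proof}

Let $\mathcal B=r^{-a}e^{-3\sigma}$ with $a>0$. The function $\log\mathcal B$ is harmonic, $\sigma_x=-\sigma/(2r)$, and $|\nabla\sigma|^2=1/(2r)$. So for any velocity field and $r\ge1$,
\begin{equation}\label{barrier}
\frac r{\mathcal B}(\bu\cdot\nabla+\mu-\Delta)\mathcal B\ge\frac32u\sigma+r\mu-a|\bu|-3\sqrt r|v|-9-2a^2 .
\end{equation}

\begin{lemma}[Tail Estimate]\label{tails}
We have $\zeta\lesssim\jb r^{-\frac12}e^{-3\sigma}$. If $\Lambda$ is large in terms of $M$ alone, which we assume from now on, then $\|\zeta\|_X\le C(M,\eta)$.
\end{lemma}
\begin{proof}
Take $a=\frac12$. By (\ref{uv}), the right side of (\ref{barrier}) is positive for $\sigma\ge C(M)$, and we compare $\zeta$ with a multiple of $\mathcal B$ there. Next take $a=3$. For $r\ge L$ we have $r\mu\ge\Lambda/\sqrt2$, so the right side is positive once $\Lambda\ge CM$. We compare in $\{r\ge L\}$.
\end{proof}

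\section{Layer Region: $H^k$ Estimates}

This section proves the following.

\begin{proposition}[Uniform Regularity]\label{smooth}
For all $i,j\ge0$ and $r\ge1$,
\[ |\p_x^i\p_y^j\zeta|\lesssim r^{-\frac12-i-\frac j2}e^{-2\sigma}. \]
\end{proposition}

We bound, by induction on $k\ge1$, the quantities
\[
Y_k(s)=1+\|\nabla\psi_k\|_{L^2(\W_s)}+\|\nabla^2\psi_k\|_{L^2(\W_s)}+\|\nabla\zeta_{k-1}\|_{L^2(\W_s)}.
\]
Given $\rho<s$, we write $Y=Y_k(s)$. The symbol $\lessapprox$ means $\lesssim$ up to a power of $(s-\rho)^{-1}$. It suffices to prove, for some $\theta>0$ and all $\rho<s\le s_0$,
\begin{equation}\label{goal}
Y_k(\rho)\lessapprox Y^{1-\theta},
\end{equation}
assuming $Y_j(s_0)\lesssim1$ for $j<k$. Indeed, $Y_k(s_0)$ is finite, and iterating (\ref{goal}) along the radii $s_0-2^{-n}(s_0-\rho)$ bounds $Y_k(\rho)$ for each $\rho<s_0$.

We use Hardy's inequality $\|g/y\|\le2\|g_y\|$, for $g$ vanishing on the wall, without further comment. At fixed $y$ we use Moser's inequality
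\begin{equation}\label{moser}
\|\p_x^ig\,\p_x^jh\|_{L^2_x}\lesssim\|g\|_{L^\infty_x}\|h\|_{H^{i+j}_x}+\|h\|_{L^\infty_x}\|g\|_{H^{i+j}_x}.
\end{equation}
For $g$ compactly supported in $\overline\HH$, with no boundary condition, we have
\begin{equation}\label{interp}
\|\nabla g\|^2\lesssim\|g\|\|\Delta g\|+\eps^2\|g_x\|^2,\qquad
\|g(\cdot,0)\|^2_{H^{1/2}}\lesssim(\|g\|+\|g_x\|)\|g_y\|.
\end{equation}
These follow, after a Fourier transform in $x$, from the half-line inequalities $\|g'\|^2\le C\|g\|\|g''\|$ and $|g(0)|^2\le2\|g\|\|g'\|$.

On the wall, $\zeta=(\zeta+u)/(1+\beta)$. Differentiating $u=\beta\zeta$ therefore gives
\begin{equation}\label{wall}
u_k=\beta\zeta_k+\varrho,\qquad\varrho=\sum_{i<k}c_i(x)\,(\zeta+u)_i .
\end{equation}
By (\ref{beta}), the coefficients $c_i$ and all their derivatives are uniformly bounded.

\begin{lemma}[Unit Scale Estimate]\label{crude}
In the original variables, every derivative of $\bu$ is $\lesssim1$ on $\{r\ge1\}$.
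\end{lemma}
\begin{proof}
Both $\bu$ and $\zeta$ are bounded. Away from the plate, and for $r\le4$ where $1/b_\eta$ has bounded derivatives, we alternate the elliptic estimates for $\Delta\psi=\zeta$ and for the Dirichlet problem (\ref{reg}).

Near a point $(x_0,0)$ with $x_0\ge2$, the slip length may be small. We use the scheme above with $\eps=1$, $\beta=b_\eta$, and windows $\{|x-x_0|<s,\ 0\le y<s\}$. We have $\|\psi_k\|_{H^1}+\|\zeta_{k-1}\|\lesssim1$, by induction or, for $k=1$, by the $H^2$ estimate for $\psi$. Since $\nabla\zeta$ is bounded by (\ref{N}), inequality (\ref{moser}) gives $\|(\bu\zeta)_k\|+\|\Delta\zeta_{k-1}\|\lesssim Y$. Test $\Delta\zeta_k=\nabla\cdot(\bu\zeta)_k+(\mu\zeta)_k$ against $\omega\psi_k$, where $\omega\ge0$ is a cutoff:
\[
\int\omega|\nabla^2\psi_k|^2+\int_{y=0}\omega\,\zeta_k(\beta\zeta_k+\varrho)\lessapprox Y.
\]
The term with $\beta$ is nonnegative. After one integration by parts in $x$, the term with $\varrho$ is controlled by the squared $L^2$ traces of $(\zeta+u)_i$ for $i<k$, which are $\lesssim Y$. So $\|\nabla^2\psi_k\|^2\lessapprox Y$ on a smaller window. Then (\ref{interp}) gives the same bound for $\|\nabla\zeta_{k-1}\|^2$. This is (\ref{goal}) with $\theta=\frac12$. Normal derivatives follow inductively from
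\begin{equation}\label{normal}
\psi_{yy}=\zeta-\eps^2\psi_{xx},\qquad\zeta_{yy}=u\zeta_x+v\zeta_y+\mu\zeta-\eps^2\zeta_{xx}.
\end{equation}
\end{proof}

We return to layer variables, with $s_0\le\frac13$. Lemma \ref{crude} gives $Y\lesssim\eps^{-C_k}$ and $\|\p_y^n\zeta_k\|\lesssim\eps^{-n-2k-2}$. Interpolating the latter, for $n=4k+4$, with $\|\zeta_k\|\lesssim Y$, we get
\begin{equation}\label{gain}
\eps\lesssim Y^{-1/C_k},\qquad\|\p_y\zeta_k\|_{L^2(\W_s)}\lesssim\eps^{-\frac32}Y.
\end{equation}
Choose equally spaced radii $\rho<\rho'<\rho''<s$. Let $\omega$ be a product of cutoffs in $x$ and in $\eps y$, equal to one on $\W_\rho$ and supported in $\W_{\rho'}$. Then $|\nabla^j\p_x^i\omega|\lessapprox\eps^j$, and $\omega_y=0$ near the wall. Recall that $\eps\lesssim\jb y^{-1}$. Put $Z=\|\nabla\zeta_{k-1}\|_{L^2(\W_{\rho''})}$.

Define the Rayleigh operator
\[ \Ray g=u\Delta g-g\Delta u=\nabla\cdot(u\nabla g-g\nabla u)=\nabla\cdot\big(u^2\nabla(g/u)\big). \]
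Since $v=-\psi_1$ and $\zeta_y=\Delta u$, applying $\p_x^{k-1}$ to (\ref{layer}) gives
\begin{equation}\label{E1}
\Ray\psi_k+F=\Delta\zeta_{k-1},\qquad
F=\sum_{j=1}^{k-1}\binom{k-1}j\big(u_j\zeta_{k-j}-\psi_{k-j}\p_y\zeta_j\big)+(\mu\zeta)_{k-1}.
\end{equation}
One more derivative gives
\begin{equation}\label{E2}
\p_x\Ray\psi_k+F_x=\Delta^2\psi_k .
\end{equation}

\begin{lemma}[Commutator Estimate]\label{comm}
If $g$ is supported in $\W_s$ and vanishes on the wall, then
\[ \Big|\int Fg\Big|\lesssim\|\nabla g\|,\qquad\Big|\int F_xg\Big|\lesssim Y\|\nabla g\|. \]
Moreover, $Z^2\lessapprox Y+\eps^2Y^2$.
\end{lemma}
\begin{proof}
Apart from the damping, $F_x$ consists of terms $u_l\zeta_j$ and $\psi_l\p_y\zeta_j$ with $j,l\ge1$ and $j+l=k+1$. We integrate the second kind by parts in $y$. All of them then contribute at most
\[ C\big(\|\jb yu_l\zeta_j\|+\|\psi_l\zeta_j\|\big)\|g_y\|. \]
Apply (\ref{moser}) to the pairs $(u_1,\zeta_1)$ and $(\psi_1,\zeta_1)$. By (\ref{co}), $\jb y|u_1|+|\psi_1|\lesssim1$ and $|\zeta_1|\lesssim e^{-y/2}$. So the bracket is $\lesssim\sum_{1\le i\le k}(\|u_i\|+\|\zeta_i\|)\lesssim Y$. In the damping terms we write $\zeta_j=\Delta\psi_j$ and integrate by parts once if $j\ge1$, and we use (\ref{co}) if $j=0$. For $F$ the same argument involves only $i\le k-1$, where the induction hypothesis applies.

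Next, (\ref{moser}) for the pairs $(u,\zeta_1)$ and $(\psi_1,\zeta_y)$ in (\ref{layer}) gives $\|\Delta\zeta_{k-1}\|\lesssim Y$. Since $\|\zeta_{k-1}\|\lesssim1$ and $\|\zeta_k\|\lesssim Y$, the bound on $Z$ is (\ref{interp}) applied to a cutoff of $\zeta_{k-1}$.
\end{proof}

The term $\varrho$ in (\ref{wall}) cannot be divided by $u$ when $\beta$ is small, so we remove it first.

\begin{lemma}[Boundary Corrector]\label{lift}
There is $\Phi$, supported in $\W_{\rho''}$, with $\Phi=\Delta\Phi=0$ and $\Phi_y=\omega\varrho$ on the wall, such that
\[ P:=\|\Phi\|+\|\Phi_x\|+\|\nabla\Phi\|+\|\nabla^2\Phi\|+\|u^{-\frac12}\Delta\Phi\| \]
satisfies $S:=1+Z+P\lessapprox Y^{1-\theta}$ for some $\theta=\theta(k)>0$.
\end{lemma}
\begin{proof}
Let $\alpha$ be dual to $x$, and let $m=\jb\alpha^{\frac12}+\eps|\alpha|$. Take the function with Fourier transform
\[ \widehat{\omega\varrho}(\alpha)\,y(1+my)e^{-my}, \]
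and multiply it by a cutoff like $\omega$ which equals one on $\W_{\rho'}$. Since $y(1+my)e^{-my}=y+O(y^3)$, the boundary values are as stated. Integrating in $y$, and using $|\alpha|\le m^2$, $\eps|\alpha|\le m$ and $u\gtrsim\min(1,y)$, we find
\[ P^2\lessapprox\|m\,\widehat{\omega\varrho}\|^2\lesssim\|\omega\varrho\|^2_{H^{1/2}}+\eps^2\|\p_x(\omega\varrho)\|^2_{L^2(y=0)}. \]
By (\ref{wall}) and (\ref{interp}), the first term is $\lessapprox Y(1+Z)$. By the $L^2$ trace inequality and (\ref{gain}), the second is $\lessapprox\eps^2Y\cdot\eps^{-\frac32}Y=\eps^{\frac12}Y^2$. We conclude with Lemma \ref{comm} and the first bound in (\ref{gain}).
\end{proof}

Now set
\[ \phi=\omega\psi_k-\Phi,\qquad Q=\frac\phi u,\qquad A=\|\nabla Q\|,\quad E=\|u\nabla Q\|,\quad D=\|\sqrt u\,\nabla^2Q\|. \]
The function $Q$ is smooth because $u>0$. On the wall we have $\phi_y=\beta\omega\zeta_k$ and $u=\beta u_y$, so
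\begin{equation}\label{cancel}
Q=0,\qquad u_yQ_y=\omega\zeta_k\qquad\text{on }y=0.
\end{equation}

\begin{lemma}[Quotient Estimate]\label{quot}
$E^2\lessapprox SA$ and $D^2\lessapprox A^2+S^2+Y(A+S)$.
\end{lemma}
\begin{proof}
Let $\mathcal C=2\nabla\omega\cdot\nabla\psi_k+\psi_k\Delta\omega$. It vanishes on the wall, $\|\mathcal C\|+\|\nabla\mathcal C\|\lessapprox\eps Y$, and
\[ \omega\Delta\psi_k=\Delta\phi+\Delta\Phi-\mathcal C,\qquad\omega\Ray\psi_k=\Ray\phi+\Ray\Phi-u\mathcal C . \]
Note that $\|\nabla(\omega Q)\|\lessapprox A$.

\emph{Step 1: Testing (\ref{E1}) against $\omega Q$.} We have $\int Q\Ray\phi=-E^2$ and
\[ \Big|\int Q\Ray\Phi\Big|=\Big|\int(u\nabla\Phi-\Phi\nabla u)\cdot\nabla Q\Big|\lesssim PA. \]
Moving the derivative off $\psi_k$ gives $|\int u\mathcal CQ|\lessapprox\eps\|\psi_k\|A\lesssim A$. Here we used $\eps\|\psi_k\|\le\|\nabla\psi_{k-1}\|$ for $k\ge2$, and $|\psi_1|\lesssim1$ for $k=1$. The terms $F$ and $\Delta\zeta_{k-1}$ contribute $\lessapprox(1+Z)A$. This proves the first bound.

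\emph{Step 2: The left side of (\ref{E2}), tested against $\omega Q$.} Write
\[ \omega\p_x\Ray\psi_k=\p_x\Ray\phi+\p_x\Ray\Phi-\p_x(u\mathcal C)-\omega_x\Ray\psi_k . \]
The first term gives
\[ \int Q\,\p_x\Ray\phi=\int u^2\nabla Q\cdot\nabla Q_x=-\int uu_x|\nabla Q|^2=O(A^2). \]
For the second, let $\tilde Q=\Phi/u$. Then
\begin{align*}
\int Q\,\p_x\Ray\Phi&=\int u^2\nabla\tilde Q\cdot\nabla Q_x\\
&=-2\int uu_x\nabla\tilde Q\cdot\nabla Q+\int\Big(\Phi_x-\frac{u_x\Phi}u\Big)(\Delta\phi-Q\Delta u).
\end{align*}
By (\ref{co}), $\|u\nabla\tilde Q\|+\|\Phi/u\|\lesssim P$, so this is $\lessapprox P(Y+P+A)$. The third term gives $\int u\mathcal CQ_x$, which is $\lessapprox YA$ because $\eps\|Q_x\|\le A$. The fourth is $\lessapprox YA$ by the divergence form of $\Ray$. The contribution of $F_x$ is $\lessapprox YA$ by Lemma \ref{comm}.

\emph{Step 3: The right side of (\ref{E2}).} Green's formula gives
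\[ \int\omega Q\,\Delta^2\psi_k=\int\Delta\psi_k\,\Delta(\omega Q)+\int_{y=0}\omega\zeta_kQ_y . \]
Terms in which a derivative falls on $\omega$ are $\lessapprox YA$. What remains of the first integral is $\int(\Delta\phi+\Delta\Phi-\mathcal C)\Delta Q$. Here
\[ \Big|\int\Delta\Phi\,\Delta Q\Big|\lesssim PD,\qquad\Big|\int\mathcal C\Delta Q\Big|=\Big|\int\nabla\mathcal C\cdot\nabla Q\Big|\lessapprox YA. \]
Since $\phi=uQ$ and $Q$ both vanish on the flat wall,
\begin{align*}
\int\Delta\phi\,\Delta Q=\int\nabla^2\phi:\nabla^2Q&=D^2+\int\nabla u\cdot\nabla|\nabla Q|^2+\int Q\,\nabla^2u:\nabla^2Q\\
&=D^2-\int_{y=0}u_yQ_y^2+O(A^2+AD).
\end{align*}
In the last line we used $|\nabla^2u|\lesssim\min(1,\sqrt u/y)$. By (\ref{cancel}), the two wall integrals cancel exactly. Combining Steps 2 and 3 with Young's inequality proves the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
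We use a weighted Hardy inequality, as in \cite{GI,GZ}. For $0<h\le1$,
\[ \int_0^{2h}g^2\,dy\lesssim\int_h^{2h}g^2\,dy+\int_0^{2h}y^2g_y^2\,dy. \]
Taking $g=\nabla Q$ gives $A^2\lesssim h^{-2}E^2+hD^2$, and hence $A\lesssim E+E^{\frac13}D^{\frac23}$. The two bounds of Lemma \ref{quot} now give in turn
\[ A\lessapprox S+S^{\frac15}D^{\frac45},\qquad D^2\lessapprox S^2+YS+Y^{\frac53}S^{\frac13}. \]
By Lemma \ref{lift}, $A+D\lessapprox Y^{1-\theta/6}$. On $\W_\rho$ we have $\psi_k=uQ+\Phi$, so $Y_k(\rho)\lesssim A+D+S$ by (\ref{co}). This proves (\ref{goal}).

Thus every $Y_k(s)$ with $s<\frac13$ is bounded, and by Sobolev embedding so is every $\zeta_k$. Lemma \ref{tails} gives $\zeta\lesssim e^{-3y/2}$, so interpolation in $x$ gives $|\zeta_k|\lesssim e^{-y}$. By Lemma \ref{BSlemma}(b),
\begin{equation}\label{psik}
|(\psi-y)_k|+\jb y|\nabla(\psi-y)_k|\lesssim1\quad\text{on }\W_{1/4},\text{ for all }k.
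\end{equation}
Now (\ref{normal}) bounds $\p_y^2\zeta_k$ in $L^\infty_xL^2_y$, hence $\p_y\zeta_k$ in $L^\infty$, and inductively all derivatives of $\zeta$ and $\psi-y$. Interpolating again, every derivative of $\zeta$ is $\lesssim e^{-\sqrt2y}$. At $x=1$ we have $\sigma\le y/\sqrt2$, so the proposition holds in $\Sigma$. Outside $\Sigma$, where $\jb\sigma\ge c\sqrt r$, we interpolate between Lemmas \ref{tails} and \ref{crude}.
\end{proof}

\section{Universal Bounds for the Prandtl Limit}

Let $\beta(x)=\beta_0+\beta_1\sqrt x$ with constants $\beta_0,\beta_1\ge0$. A \emph{Prandtl flow with slip $\beta$} is a smooth solution, on $\{x>0,\ y\ge0\}$, of
\[ uu_x+vu_y=u_{yy},\quad u_x+v_y=0,\qquad v=u-\beta u_y=0\text{ on }y=0,\qquad u|_{y=\infty}=1, \]
such that $\zeta:=u_y\ge0$ and, for some positive constants,
\begin{equation}\label{H}
u\ge c\min(1,y/\sqrt x),\qquad|\p_x^i\p_y^j\zeta|\le C_{ij}\,x^{-\frac12-i-\frac j2}e^{-y/\sqrt x}.
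\end{equation}
The Blasius flow is an example with $\beta=0$.

\begin{lemma}\label{prandtl}
There is an absolute constant $C_*$, independent of $\beta$ and of the constants in (\ref{H}), such that at $x=1$ every Prandtl flow satisfies
\[ f'(y)\le u\le1,\qquad|\zeta|+|\zeta_x|+|\zeta_y|\le C_*e^{-y}. \]
\end{lemma}
\begin{proof}
In von Mises variables, let $U(x,\psi)=u$, $W=U^2$ and $\tau=\zeta(x,0)$. Bars denote the Blasius quantities. Then
\[ U_x=\tfrac12W_{\psi\psi},\qquad W_\psi=2\zeta,\qquad U(x,0)=\beta\tau . \]
By (\ref{H}), $\int(1-U)\,d\psi\to0$ as $x\to0$. All constants below are absolute.

\emph{Step 1: Comparison.} Suppose $U,\tilde U$ have slips $\beta\le\tilde\beta$. Let $H$ be smooth, bounded, nondecreasing, and zero on $(-\infty,0]$. Then
\[ \int(U-\tilde U)_xH(W-\tilde W)\,d\psi\le-(\tau-\tilde\tau)H(W-\tilde W)\big|_{\psi=0}\le0, \]
because $\beta\tau>\tilde\beta\tilde\tau$ forces $\tau>\tilde\tau$. Letting $H$ tend to the Heaviside function shows that $\int(U-\tilde U)_+$ is nonincreasing. It tends to zero as $x\to0$, so $U\le\tilde U$.

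In particular $U\ge\bar U$. Since $y=\int_0^\psi U^{-1}$, at $x=1$ we get $\psi\ge f(y)\ge y-d$ and $u\ge f'(y)$. If $\beta\equiv0$, then $U=\bar U$ and we are done. Assume from now on that $\beta>0$.

\emph{Step 2: Monotonicity.} For $\lambda\ge1$, the flow $U(\lambda^2x,\lambda\psi)$ has slip $\beta(\lambda^2x)/\lambda\le\beta(x)$. Hence
\[ U(\lambda^2x,\psi)\le U(\lambda^2x,\lambda\psi)\le U(x,\psi). \]
So $U_x\le0$, $W$ is concave in $\psi$, and $\tau=U(x,0)/\beta$ is nonincreasing. It follows that
\[ x\tau\le\int_0^x\tau=\int(1-U)\,d\psi\le\int(1-\bar U)\,d\psi=C\sqrt x, \]
and $0\le\zeta\le\tau\le Cx^{-\frac12}$. Concavity also gives $\beta^2\tau^2+2\tau\sqrt x\ge\bar W(x,\sqrt x)=c$. Together with $W\le1$, these bounds show that $W(x,0)=\beta^2\tau^2$ is comparable to $\beta^2/(x+\beta^2)$. We may therefore choose $a(x)=C\beta^2/(x+\beta^2)$ with
\[ W(x,0)<a\le CW,\qquad a'\ge-a/x. \]

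\emph{Step 3: A bound of Aronson--B\'enilan type \cite{AB}.} Let $\Theta=-UU_x\ge0$. Differentiating $W_x=UW_{\psi\psi}$ and the wall condition $U_\psi=1/\beta$ gives
\begin{equation}\label{Theta}
\Theta_x-U\Theta_{\psi\psi}=-\frac{\Theta^2}W,\qquad\Theta_\psi=\frac\Theta{\beta U}+\frac{U\beta'}{\beta^2}\ \text{ on }\psi=0.
\end{equation}
For $x>x_0>0$ put $\Theta^*=3(W+a)/(x-x_0)$. Then
\[
\Theta^*_x-U\Theta^*_{\psi\psi}\ge-\frac{6(W+a)}{(x-x_0)^2}>-\frac{(\Theta^*)^2}W,\qquad\Theta^*_\psi<\frac{\Theta^*}{\beta U}\ \text{ on }\psi=0 .
\]
Also $\Theta<\Theta^*$ near $x=x_0$ and for large $\psi$. As $\beta'\ge0$, there can be no first point of contact. Letting $x_0\to0$ gives $0\le\Theta\le CW/x$.

\emph{Step 4: The gradient.} Fix $\psi_*\ge0$ and let $m=U(1,\psi_*)$. Consider the box
\[ 1-cm^3<x\le1,\qquad|\psi-\psi_*|<cm^2,\qquad\psi\ge0. \]
Since $|W_\psi|\le C$ and $|W_x|\le CW$, the function $U$ is comparable to $m$ there. Rescale $x$ by $m^3$ and $\psi$ by $m^2$. By (\ref{Theta}), the bounded function $\Theta/m^2$ solves a uniformly parabolic equation with Lipschitz coefficient $U/m$ and bounded right side. If the box meets the wall, then $m\le C\beta$, so the rescaled Robin condition has bounded Lipschitz coefficients. The local $W^{2,1}_p$ estimate \cite[Ch.~VII]{Li} bounds the rescaled gradient. That is, $|\Theta_\psi(1,\psi_*)|\le C$.

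For $\psi\ge1$ and $\frac12\le x\le1$, the function $1-W\le1-\bar W\le Ce^{-\psi}$ solves a uniformly parabolic equation with Lipschitz coefficient. Interior Schauder estimates then give $\Theta+|\Theta_\psi|+W_\psi\le Ce^{-\psi}$ at $x=1$. Finally, in the variables $(x,y)$,
\[ \zeta_y=-\Theta,\qquad\zeta_x=-\Theta_\psi+\Theta\,\frac vu,\qquad0\le\frac vu=\int_0^\psi\frac\Theta{U^3}\le C. \]
Since $\psi\ge y-d$, the lemma follows.
\end{proof}

\section{Global Existence}

Choose an absolute constant $N_*\ge\max(1,C_*)$ with $f'(y)\ge\min(1,y)/N_*$. Fix $M=N_*+2$, and then fix $\Lambda$ as in Lemma \ref{tails}.

\begin{lemma}[Improvement of $N$]\label{improve}
There are $B_0,\eta_0$ such that, for $B\ge B_0$ and $\eta\le\eta_0$, every regularized flow with $N\le M$ has $N\le M-1$.
\end{lemma}
\begin{proof}
Otherwise there are flows with $B_n\to\infty$, $\eta_n\to0$ and $N\le M$, and points $z_n$ at which (\ref{N}) fails for $N=M-1$. We pass to subsequences freely. There are three cases.

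\emph{Case 1: $z_n$ is bounded.} Let $1\le\rho\le B_n^3$. The maximum principle in the half-disc of radius $\rho$ gives $\zeta\le M/B_n+M\rho^{-\frac12}$ there. So $\zeta\to0$ locally uniformly. By Lemma \ref{crude} its derivatives also tend to zero locally in $\{r\ge1\}$. By (\ref{BS}) and (\ref{N}), $u\to1$ locally uniformly. This is a contradiction.

\emph{Case 2: $\sigma(z_n)\to\infty$.} This contradicts (\ref{uv}) and Proposition \ref{smooth}.

\emph{Case 3: $\sigma(z_n)$ is bounded and $x_n\to\infty$.} Use layer variables with $R=x_n$. Then $z_n$ becomes $(1,y_n)$ with $y_n$ bounded, and $\sigma(z_n)=(1+o(1))y_n/\sqrt2$. By Proposition \ref{smooth} and (\ref{psik}), the flows converge in $C^\infty_{loc}(\{x>0,\ y\ge0\})$. The limit has $\zeta=u_y\ge0$ and satisfies (\ref{H}). By (\ref{uv}), $u\to1$ as $y\to\infty$. Integrating (\ref{layer}) from $y=\infty$ gives
\[ uu_x+vu_y=u_{yy}+\mu(1-u),\qquad\mu\ge0. \]

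Suppose first that $\beta(1)\to\infty$. By (\ref{beta}), applied at all scales, $\beta\to\infty$ locally uniformly. So the limit has $\zeta=0$ on the wall, and
\[ \frac d{dx}\int u(1-u)\,dy=-\mu\int(1-u)\,dy\le0. \]
The integral on the left tends to zero as $x\to0$. Hence $u\equiv1$.

Suppose instead that $\beta(1)$ stays bounded. Since $\beta(1)\ge\eta R^\eta$ and $\eta(\eta L)^\eta=1/\eta$, we have $R<\eta L$ for large $n$. So $R/L\to0$ and $\mu\to0$, and the regularizing part of $\beta$ converges to some $\beta_1\sqrt x$. The other part is $BR^{-\frac12}\chi(Rx/B^3)$. Either it tends to zero, or $R\le CB^2$ and the factor $\chi$ is eventually one on compact sets. In both situations it converges to a constant $\beta_0$. Thus the limit is a Prandtl flow with slip $\beta_0+\beta_1\sqrt x$.

In either event the limit obeys the bounds of Lemma \ref{prandtl}. The term $r|\zeta_{xx}|$ in (\ref{N}) carries a factor $\eps^2$ in layer variables and disappears. So the upper bounds in (\ref{N}) hold at $z_n$ with $N=N_*+o(1)$. So does the lower bound on $u$. When the limit vanishes on the wall, this uses the $C^1$ convergence and $u(1,0)\ge0$ along the sequence. We again have a contradiction.
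\end{proof}

We use the Leray--Schauder theorem in the following form \cite[Theorem 3.2]{Ra}. Let $T:[0,t_0]\times X\to X$ be continuous and compact, with $T(0,\cdot)=0$. Then the connected component of $(0,0)$ in $\{(t,\zeta):\zeta=T(t,\zeta)\}$ is unbounded or meets $\{t=t_0\}$.

\begin{proposition}[Existence]\label{exist}
For each $B\ge B_0$, the problem (\ref{NS}), (\ref{BC}) has a symmetric solution satisfying (\ref{BS}), (\ref{N}) with $N=M$, (\ref{uv}), (\ref{psik}), $0\le\zeta\le M$ in $\HH$, and the estimates of Proposition \ref{smooth}.
\end{proposition}
\begin{proof}
Fix $\eta\le\eta_0$. Let $t=1/B\in[0,1/B_0]$, and set $1/b_\eta=0$ when $t=0$. The function $1/b_\eta$ and its derivatives are $O_\eta(\jb x^{-3})$, uniformly in $t$. They depend continuously on $t$, locally uniformly in $x$.

Given $\zeta\in X$, define $\bu$ by (\ref{BS}). It is H\"older continuous, and $|\bu-e_1|\le C\|\zeta\|_X\jb r^{-1}$ by Lemma \ref{BSlemma}(a). Let $T(t,\zeta)=\tilde\zeta$ be the bounded solution, tending to zero at infinity, of
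\[ \bu\cdot\nabla\tilde\zeta+\mu\tilde\zeta=\Delta\tilde\zeta,\qquad\tilde\zeta(x,0)=1_{x>0}\,u(x,0)/b_\eta . \]
It is obtained by solving on large half-discs with zero data on the arc, and it is unique by the maximum principle. Since $\Lambda\ge100$, inequality (\ref{barrier}) with $a=3$ supplies a barrier for large $r$. Therefore
\begin{equation}\label{Tbound}
|\tilde\zeta|\le C(\eta,\|\zeta\|_X)\jb r^{-3}e^{-3\sigma}.
\end{equation}
Together with local H\"older estimates away from the origin, this makes $T$ compact. Continuity follows from compactness and uniqueness. By elliptic regularity, the fixed points with $t>0$ are regularized flows.

Let $\mathcal S$ be the component of $(0,0)$, and let $\mathcal G\subset\mathcal S$ be the set where $N\le M$. It contains $(0,0)$, where $N=1$. For a sequence of fixed points converging in $X$, the velocities converge uniformly, and the vorticities converge in $C^2_{loc}(\{r\ge1\})$. By Schauder estimates, (\ref{Tbound}) also holds for their first two derivatives in $\{r\ge1\}$. Hence $\mathcal G$ is closed, and the best constants in the upper bounds of (\ref{N}) are continuous on $\mathcal S$. The best constant in the lower bound is continuous at points of $\mathcal G$, because $\inf u>0$ there. By Lemma \ref{improve}, $\mathcal G$ is therefore open in $\mathcal S$.

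So $\mathcal G=\mathcal S$. By Lemma \ref{tails}, $\mathcal S$ is bounded. It thus reaches $t=1/B_0$ and, being connected, contains a flow for every $B\ge B_0$.

Now fix $B$ and let $\eta\to0$. Then $b_\eta\to b$ and $\mu\to0$ in $C^\infty_{loc}$. The listed estimates are uniform in $\eta$, so a subsequence converges in $C^\infty_{loc}(\overline\HH\setminus\{0\})$ to a solution of (\ref{reg}) with slip $b$ and $\mu=0$. Extend $\psi$ oddly in $y$. As $\psi=\zeta=0$ on the negative axis, the extension solves the vorticity equation in $\mathbb R^2\setminus\Gamma$. This domain is simply connected, so a pressure exists. The condition at infinity follows from (\ref{uv}).
\end{proof}

\section{Weighted $L^1$ Estimate and Optimal Decay}

From now on $\bu$ is the solution of Proposition \ref{exist}. Implicit constants may also depend on the exponents $\delta$ and $a$ below.

\begin{lemma}[Prandtl Residual]\label{residual}
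For $r\ge1$,
\begin{equation}\label{uall}
|\p_x^i\p_y^j(u-1)|\lesssim r^{-i-\frac j2}(r^{-\frac12}+e^{-\sigma}).
\end{equation}
In $\Sigma$, the residual $\mathcal P=uu_x+vu_y-u_{yy}$ satisfies $|\mathcal P|\lesssim x^{-\frac32}$.
\end{lemma}
\begin{proof}
In layer variables, $u_y=\zeta+\eps^2v_x$, and all derivatives of $v$ are bounded. This gives (\ref{uall}) in $\Sigma$ for $j\ge1$. For $j=0$, integrate down from $y=1/(8\eps)$, where $(u-1)_i=O(\eps)$ by (\ref{psik}). In the same way, (\ref{layer}) gives $\p_y\mathcal P=O(\eps^2)$, while $\mathcal P=O(\eps)$ at $y=1/(8\eps)$. So $\mathcal P=O(\eps)$, which is the stated bound.

Outside $\Sigma$, for large $r$, we have $u-1=O(r^{-\frac12})$, and $\Delta u=\zeta_y$ is $O(e^{-c\sqrt r})$ with all its derivatives. Interior estimates on discs of radius $cr$ give (\ref{uall}).
\end{proof}

Since $u>0$, we may again use von Mises variables. Let
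\[ \xi=\frac\psi{\sqrt x},\qquad\gamma=\frac B{\sqrt x},\qquad\varphi=U^2-\bar U^2. \]
The equation is $U_x=\frac12(U^2)_{\psi\psi}+\mathcal P/U$. In layer variables, for $y\lesssim1$, we have $\psi\le y(u+Cy)\lesssim u^2$. Also $u(x,0)=b\zeta\lesssim\gamma$. Hence for $x\ge2$,
\begin{equation}\label{Ulow}
U,\bar U\gtrsim\min(1,\sqrt\xi),\qquad|\varphi(x,0)|\lesssim\min(1,\gamma^2).
\end{equation}

\begin{lemma}\label{decay}
For every $a\in(0,1)$ and $x\ge B^2$, we have $|\varphi|\lesssim\gamma^2+\gamma^a\min(1,\xi)$.
\end{lemma}
\begin{proof}
\emph{Step 1: Away from the wall.} Fix a small $\delta>0$. Let $h=x^{\frac12+\delta}$ and $w=\psi\,\vartheta(\psi/h)$, where $\vartheta$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $2$. Since $|\psi-y|\lesssim\sqrt x$ in $\Sigma$, the support of $w$ lies in $\Sigma$ for $x\ge x_0(\delta)$. By (\ref{uall}), $|U-\bar U|\lesssim x^{-\frac12}$ for $\psi\ge h$. Kato's inequality gives
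\[ \p_x|U-\bar U|\le\tfrac12\p_\psi^2|\varphi|+|\mathcal P|/U. \]
Integrate against $w$, whose derivatives $w_x$ and $w_{\psi\psi}$ are supported in $h\le\psi\le2h$:
\[ \frac d{dx}\int w|U-\bar U|\,d\psi\lesssim|\varphi(x,0)|+h^2x^{-\frac32}\lesssim Bx^{-\frac12}+x^{-\frac12+2\delta}. \]
We integrate from $x_0$ and divide by $x$. For $\gamma\le1$ the result is
\[ \int_0^{x^\delta}\xi\,|U-\bar U|\,d\xi\lesssim\gamma^{1-4\delta}. \]
For fixed $\xi_0>0$, all $\xi$-derivatives of $U-\bar U$ are bounded on $\xi\ge\xi_0$. Taking $\delta$ small and interpolating, we get $|\varphi|\le C(\xi_0)\gamma^a$ there.

\emph{Step 2: Near the wall.} As in \cite{Se,Iy}, $\varphi$ satisfies
\[ \varphi_x-U\varphi_{\psi\psi}+V\varphi=2\mathcal P,\qquad V=-\frac{(\bar U^2)_{\psi\psi}}{U+\bar U}\ge0. \]
On $\{x\ge B^2,\ 0\le\xi\le\xi_0\}$ consider $\varphi^*=C_1\gamma^2+C_2\gamma^a(\xi-\xi^{3/2})$. By (\ref{Ulow}),
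\[ x\,(\varphi^*_x-U\varphi^*_{\psi\psi})\ge C_2\gamma^a(c-\xi_0)-C_1\gamma^2, \]
whereas $x|\mathcal P|\lesssim\gamma$. Fix $\xi_0<\min(c/2,1/4)$. Choose $C_1$ so that $|\varphi|\le\varphi^*$ on $\psi=0$ and on $x=B^2$. Then choose $C_2$ so large that $\varphi^*$ is a supersolution and, by Step 1, dominates $|\varphi|$ on $\xi=\xi_0$. The maximum principle gives $|\varphi|\le\varphi^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence and (i) follow from Proposition \ref{exist} and Lemma \ref{residual}.

For (ii), use layer variables at a scale $R\ge B^2$. Let $y(\psi)$ and $\bar y(\psi)$ be the heights of the streamline $\psi$ in our flow and in the Blasius flow. By (\ref{Ulow}), both are $\lesssim\gamma$ for $\psi\le\gamma^2$. For larger $\psi$, Lemma \ref{decay} gives
\[ |y(\psi)-\bar y(\psi)|\lesssim\gamma+\int_{\gamma^2}^\psi\frac{|\varphi|}{U\bar U(U+\bar U)}\lesssim\gamma^a\jb\psi. \]
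As $f'\le1$, it follows that $|\psi-\sqrt xf(y/\sqrt x)|\lesssim\gamma^a\jb y$. By (\ref{uall}), all derivatives of $u-\bar u$ are bounded. Interpolation therefore gives $|u-\bar u|\lesssim\gamma^{a-2\delta}$ for $y\le\gamma^{-\delta}$. For $y\ge\gamma^{-\delta}$, (\ref{uall}) directly gives $|u-\bar u|\lesssim\gamma$. A last interpolation on unit boxes bounds each derivative by $C\gamma^{a-3\delta}$. Since $a<1$ and $\delta>0$ are arbitrary, this is (\ref{rate}).

For (iii), part (ii) and the bound (\ref{N}) show that $x^{-\frac12}\int_0^\infty y\zeta\,dy\to d$ as $x\to\infty$. For fixed $z\in\HH$ and $z'=Rs+iy'$ with $y'=o(R)$, the kernel in (\ref{BS}) at $(Rz,z')$ equals
\[ \frac{y'}R\,\frac y{\pi|z-s|^2}\,(1+o(1)). \]
The decay in (\ref{N}) allows us to pass to the limit, and
\[ R^{-\frac12}G\zeta(Rz)\to\frac d\pi\int_0^\infty\frac{y\sqrt s}{|z-s|^2}\,ds=d\operatorname{Re}\sqrt z. \]
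Since $\zeta$ is exponentially small in sectors away from the plate, interior elliptic estimates upgrade this to convergence in $C^1_{loc}(\HH)$.
\end{proof}

\end{document}
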